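\documentclass[a4paper,11pt,leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\bS}{\mathbb S}
\newcommand{\g}{\mathfrak g}
\newcommand{\eps}{\varepsilon}
\newcommand{\id}{\mathrm{id}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title[Classification of quasiregularly elliptic manifolds]{Classification of quasiregularly elliptic manifolds with finite fundamental group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that four conditions on a closed oriented $n$-manifold $N$ with finite fundamental group are equivalent: (1) $N$ is quasiregularly elliptic, (2) $N$ is elliptic in the sense of Gromov, (3) $N$ receives a mapping of bounded length distortion from $\R^n$, and (4) the real cohomology algebra of the universal cover of $N$ embeds into $\bigwedge^*\R^n$. In particular, a closed quasiregularly elliptic manifold need not be formal.
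\end{abstract}

\subjclass[2020]{30C65 (53C23, 55P62, 57M12)}

\maketitle

\section{Introduction}

This article concerns the problem, going back to Gromov and Rickman, of determining the closed \emph{quasiregularly elliptic} manifolds. These are the closed, connected, and oriented Riemannian $n$-manifolds $N$ for which some non-constant continuous map $f\in W^{1,n}_{\mathrm{loc}}(\R^n,N)$ satisfies
\[
|Df|^n\le KJ_f\quad\text{a.e.}
\]
with a constant $K$. There are two related notions. The manifold $N$ is \emph{elliptic} \cite[2.41]{Gr} if there is a Lipschitz map $f\colon\R^n\to N$ with $\limsup_{r\to\infty}r^{-n}\int_{|x|<r}J_f>0$. It is \emph{BLD-elliptic} if there is a map $\R^n\to N$ of \emph{bounded length distortion} \cite{MV}. Here a locally Lipschitz map is \emph{$L$-BLD} if, almost everywhere, $J_f>0$ and $L^{-1}|v|\le|Df\,v|\le L|v|$ for all $v$.

The problem is solved in dimensions two and three \cite{Jo} and, up to homeomorphism, in dimension four \cite{HP,MP,PZ}. In all dimensions, Varopoulos' theorem \cite{VSC} bounds the order of growth of $\pi_1(N)$ by $n$. Luisto and Pankka \cite{LP} studied the manifolds attaining this bound; see \cite[Section 1.2]{MP} for a correction to their result. We consider the opposite extreme, in which $\pi_1(N)$ is finite.

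The known obstructions in this case are cohomological. After the work of Bonk and Heinonen \cite{BH} and Prywes \cite{Pr}, Heikkil\"a and Pankka \cite{HP} proved that \emph{the real cohomology algebra of a closed quasiregularly elliptic $n$-manifold embeds into $\bigwedge^*\R^n$}. Constructions are scarce. The examples of Rickman \cite{Ri}, Piergallini and Zuddas \cite{PZ}, and Luisto and Prywes \cite{LPr} all come from branched covers by tori.

We prove the converse of the Heikkil\"a--Pankka theorem for simply connected manifolds. This yields a classification in every dimension.

\begin{theorem}\label{thm:main}
Let $N$ be a closed, connected, and oriented Riemannian $n$-manifold, $n\ge2$, with finite fundamental group and universal cover $\tilde N$. The following conditions are equivalent:
\begin{enumerate}
\item $N$ is quasiregularly elliptic,
\item $N$ is elliptic,
\item $N$ is BLD-elliptic, and
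\item there is an embedding of graded algebras $H^*(\tilde N;\R)\to\bigwedge^*\R^n$.
\end{enumerate}
\end{theorem}

Gromov suggested a link between (1) and (2), and Manin and Prywes \cite{MP} ask whether they are equivalent for closed manifolds. They also record Pankka's suggestion that (1) implies (3). Theorem \ref{thm:main} settles both questions for finite fundamental groups. We do not treat infinite fundamental groups.

The closest earlier result is due to Berdnikov, Guth, and Manin \cite[Theorems C and C$'$]{BGM}: \emph{conditions {\rm(2)} and {\rm(4)} are equivalent for formal simply connected manifolds}. They ask whether a non-formal simply connected manifold can be elliptic. The standard test case is the following manifold, which is suspected in \cite{MP} not to be elliptic.

\begin{corollary}
Let $N^7$ be the total space of the pull-back of the Hopf fibration $\bS^7\to\bS^4$ by a map $\bS^2\times\bS^2\to\bS^4$ of degree one. Then $N^7$ is BLD-elliptic, although it is not formal and receives no map of non-zero degree from the $7$-torus.
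\end{corollary}

Indeed, $H^*(N^7;\R)$ is isomorphic to the subalgebra of $\bigwedge^*\R^7$ generated by $e_{12}$, $e_{13}$, $e_{34567}$, and $e_{24567}$. The last assertion holds because formality passes to targets of maps of non-zero degree \cite{MSZ}. The next corollary is also immediate from (4).

\begin{corollary}
Among closed simply connected manifolds, quasiregular ellipticity depends only on the real cohomology algebra. It is preserved under products and passes to targets of maps of non-zero degree.
\end{corollary}

\subsection{Sketch of the proof of Theorem \ref{thm:main}}

Clearly (3) implies (1) and (2). After lifting to $\tilde N$, condition (1) implies (4) by \cite[Theorem 1.1]{HP}, and (2) implies (4) by \cite[Theorem 2.3]{BGM}. It remains to prove that (4) implies (3). Since $\bS^2$ is BLD-elliptic, we assume from now on that $n\ge3$ and that $N$ is simply connected.

In Section \ref{sec:cancel} we prove a cancellation theorem which turns maps of large degree into BLD maps. It reduces the problem to finding a Lipschitz map whose Jacobian has uniformly positive averages on \emph{all} large cubes. In Section \ref{sec:conn} we replace maps by systems of differential forms, called connections. At length scale $t$, the embedding in (4) is a connection up to an error of order $1/t$, which is caused by the Massey products of $N$.

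We descend from a very large scale to scale one and sweep these errors into thin walls. There the scalability theory of Berdnikov and Manin \cite{BM} absorbs them, but positivity of the Jacobian is lost. In Section \ref{sec:walls} we show that, outside a still thinner set, the connection can be induced by maps into $\R^n$. These maps assemble into a map to a torus, and the cancellation theorem for this map restores positivity.

Each repair creates a large distortion, and there is no bound on the number of scales needing repair. In Section \ref{sec:descent} we keep these distortions from multiplying. We record the distortion in a Riemannian metric, and reset this metric along the next walls at a summable cost.

Distances in $\R^n$ are measured in the maximum norm, and $U_r(E)$ is the closed $r$-neighborhood of a set $E$.

\section{Cancellation of negative simplices}\label{sec:cancel}

In this section we deform maps of large degree into BLD maps, in the spirit of Edmonds' three-dimensional theorem \cite{Ed}. The target $Y$ is either a flat $n$-torus or $N$. By Nash's theorem we may regard $N$ as a smooth semialgebraic submanifold of a Euclidean space.

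Let $f$ be a map from an oriented $n$-manifold to $Y$. A \emph{simple branch point} has a neighborhood in which $f$ is topologically the orientation preserving winding map $(re^{i\vartheta},u)\mapsto(re^{2i\vartheta},u)$. A \emph{pair} consists of two points with the same image at which $f$ is an orientation preserving local homeomorphism. To \emph{move} a pair is to follow a path of pairs.

Two points are \emph{twins} if they form a pair which can be moved to a pair of distinct points in a winding neighborhood. Being \emph{linked} is the smallest equivalence relation which contains the twins and is preserved by moving pairs.

A \emph{reservoir} consists of open sets $O_0\subset O$ with the following properties. On $O$, the map $f$ is an orientation preserving local homeomorphism apart from simple branch points, and these lie outside $O_0$. Moreover, $f(O_0)=Y$, and distinct points of $O_0$ with the same image are twins within $O$.

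\begin{lemma}\label{lem:reservoir}
A $\pi_1$-surjective Lipschitz map from a domain of $\R^n$ to $Y$ acquires a reservoir after a compactly supported Lipschitz homotopy.
\end{lemma}

\begin{proof}
Cover $Y$ by finitely many small convex balls, and let $O_0$ be their disjoint union. For any two intersecting balls, choose an arc which starts in the intersection and leaves both balls. Extend both copies by tubes along the arc, and join the ends of the tubes by a ball on which the map winds twice. This defines a reservoir on an oriented $1$-handlebody. By $\pi_1$-surjectivity, the handlebody embeds into the domain so that the two maps on it are homotopic. Now extend the homotopy.
\end{proof}

The \emph{standard triangulation} of mesh $\mu$ is cut out by the hyperplanes $x_i\in\mu\Z$ and $x_i-x_j\in\mu\Z$. In the winding balls above we use, in charts, the product of the identity and a planar map which opens six sectors of this triangulation linearly to angles $2\pi/3$. Elsewhere we take the reservoir to be a local diffeomorphism. A slightly smaller reservoir then survives linear interpolation on fine subdivisions.

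We use the following form of Thurston's jiggling \cite{Th}. Suppose that $|Df|\le\rho$, where $\log\rho$ is bounded and $1$-Lipschitz, and take a small mesh $\mu$. Keep the values of $f$ at the vertices in the reservoirs. Move each other value in turn, by at most $\rho\mu$, to a point of a fixed fine net in $Y$. Choose this point at distance at least $c\rho\mu$ from the affine hull of the values already placed in each incident simplex. This is possible because only boundedly many thin slabs are excluded. Then interpolate linearly and, if $Y=N$, project to $N$.

The \emph{jiggled} map is within $C\rho\mu$ of $f$ and satisfies
\begin{equation}\label{eq:fat}
L_0^{-1}\rho|v|\le|Df\,v|\le L_0\rho|v|
\end{equation}
on each simplex. Here $L_0$ depends only on $n$ and on the corresponding constant in the reservoirs. We call a simplex \emph{positive} or \emph{negative} according to the sign of $J_f$.

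\begin{theorem}\label{thm:cancel}
Let $\mathcal F$ be a finite family of smooth semialgebraic embeddings into $Y$ of $n$-simplices of a standard triangulation. Let the bounded domain $M\subset\R^n$ be the interior of a subcomplex. Suppose that $f\colon\bar M\to Y$ has a reservoir and is, on each $n$-simplex, a member of $\mathcal F$ up to translation of the simplex. Let $a$ be the number of $n$-simplices meeting $\partial M$ or the reservoir. If
\[
\int_MJ_f\ge C(\mathcal F)\,a,
\]
then there is a BLD map $f'\colon\bar M\to Y$ with $f'=f$ on $\partial M$. Moreover,
\begin{enumerate}
\item[(a)] if $Y$ is a torus, then $f'$ is homotopic to $f$ relative to $\partial M$, and
\item[(b)] if \eqref{eq:fat} holds, then $f'$ is $L(n,L_0)$-BLD with respect to a Lipschitz Riemannian metric $G$ on $\bar M$ which equals $\rho^2dx^2$ near $\partial M$.
\end{enumerate}
\end{theorem}

No bound on $G$ is claimed. The point of (b) is that the constant $L(n,L_0)$ does not depend on $M$ or $\mathcal F$.

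\begin{proof}
The images of all facets lie in a fixed semialgebraic hypersurface. Any two points outside it are joined by a path with a bounded number of transversal crossings. At each crossing the local degree of $f$ changes by at most $(n+1)a$. Thus, for large $C(\mathcal F)$, the local degree is everywhere at least $Da$, where $D=D(n)$ is as large as we wish.

\emph{Step 1: Partners.} Divide each negative simplex barycentrically into $n+1$ cubes. We subdivide these cubes, one after another, into small \emph{boxes} $\sigma$. At the same time we choose pairwise disjoint \emph{partners}, that is, lifts of the sets $f(\sigma)$ to interiors of positive simplices. The partners avoid the union $A$ of the $a$ exceptional simplices.

Suppose that some cubes have been treated, and let $\Sigma$ be the union of the boundaries of all current cells. By multitransversality, an arbitrarily small smooth perturbation vanishing on $A$ makes $f$ at most $n$-to-one on $\Sigma\setminus A$. The earlier partners persist under the perturbation.

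A point $y\in Y$ now has at most $a+n$ preimages in $A\cup\Sigma$, and each lies in at most $C(n)$ closed cells. Let $\nu$ be the number of its negative preimages outside $A\cup\Sigma$. Comparison with a nearby generic point shows that $y$ has at least $Da+\nu-C(n)(a+n)$ positive preimages outside $A\cup\Sigma$. At most $\nu+C(n)(a+n)$ of them lie in partners. So at least $3^n$ are free if $D$ is large. By compactness, every small enough subset of $Y$ has $3^n$ free lifts in distinct simplices. Subdivide the next cube by a fine grid. Each of its boxes meets fewer than $3^n$ others, so their partners can be chosen greedily.

\emph{Step 2: Removing the boxes.} This step is a local form of Alexander's construction \cite{Al}. Fix a bilipschitz reflection $\iota$ in the boundary of the standard cube which preserves rays, is a diffeomorphism off the boundary, and is smooth up to the open facets. Transfer it to each box $\sigma$, and extend $f|\sigma$ to an embedding $e_\sigma$ of a neighborhood of $\sigma$.

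Let $\sigma'\subset\operatorname{int}\sigma$ be a smooth convex body, in the coordinates of the box, close to $\sigma$. Redefine $f=e_\sigma\circ\iota$ on $\sigma\setminus\operatorname{int}\sigma'$. This map preserves orientation and agrees with the old one on $\partial\sigma$. It sends $\partial\sigma'$ to the boundary of a ball $\Delta_\sigma$ slightly larger than $f(\sigma)$. We may assume that the partners extend to disjoint lifts $\Delta_\sigma^+$ of these balls.

Remove the interiors of all $\sigma'$ and $\Delta_\sigma^+$, and identify $\partial\sigma'$ with $\partial\Delta_\sigma^+$ by means of $f$. Call the resulting sphere $S_\sigma$. The new manifold $M'$ is obtained from $M$ by surgeries on $0$-spheres, with belt spheres $S_\sigma$. The induced map $f\colon M'\to Y$ has positive Jacobian, and it is a local diffeomorphism near each $S_\sigma$. It remains to undo the surgeries.

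\emph{Step 3: Dual loops.} Let $M_0$ be the set of points of $M'\setminus\bigcup S_\sigma$ at which $f$ is a local homeomorphism. It is connected, since it arises from $M$ by removing disjoint balls and a set of codimension two. Consider the points of $M_0$ linked to a point of $O_0$, using paths in $M_0$ and branch points of the reservoir. They form an open and closed set. Indeed, each $x\in M_0$ forms a pair with a point of $O_0$, this pair can be moved throughout a neighborhood of $x$, and all points of $O_0$ in one fiber are linked. Hence every pair in $M_0$ is linked.

For each $\sigma$, choose a pair in $S_\sigma\times O_0$ and move it slightly to either side of $S_\sigma$. The two resulting pairs are linked. Each linking is witnessed by finitely many paths of pairs, whose images form a tree with leaves at branch values.

We first make $f$ smooth along these paths. Call a branch point \emph{round} if, near it, $f$ is a diffeomorphism followed by the doubling of angles in the normal discs of a smooth submanifold of codimension two. Near a generic branch point $x_0$ of the reservoir, use normal coordinates along the branch values. Up to a term with small Lipschitz constant, $f$ then has the form
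\[
(z,u)\mapsto(\psi(z),u+\psi'(z)),
\]
where $\psi,\psi'$ are positively homogeneous and the planar map $\psi$ has degree two. Cut off the small term. Deform $\psi'$ to zero, and deform $\psi$, linearly in polar coordinates, to the winding map. Let the parameter of this deformation vary slowly with $\log|x-x_0|$. Then the branch points near $x_0$ become round.

Since $n\ge3$, we may assume that the trees are embedded, that trees for different $\sigma$ are disjoint, and that the paths end at round points. We may also assume that the paths cross cell boundaries only transversally in open facets. We smooth $f$ near these crossings. The two one-sided differentials differ by a matrix of rank at most one, so the determinant is affine on the segment joining them. Thus all changes so far preserve \eqref{eq:fat} on $M_0\subset M$, with a constant depending only on $n$ and $L_0$.

Suppose that $x,y$ are twins along an arc $\alpha$, and that $y,z$ are twins along another arc, with $z\ne x$. A neighborhood of the two lifts of $\alpha$ is a double branched cover of a thin neighborhood of $\alpha$. There, compose $f$ with a compactly supported isotopy which pushes the branch value along $\alpha$ almost to $f(x)$. By uniqueness of tubular neighborhoods, we can keep the branch points round. A small loop around the displaced branch values now moves $(x,z)$ to $(y,z)$. So $x$ and $z$ have become twins.

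Working from the leaves of the trees, we turn all our linked pairs into twins. For each $\sigma$, the two paths of pairs then close up to a circle $\lambda_\sigma\subset M'$ which doubly covers an embedded arc. These circles are disjoint. The circle $\lambda_\sigma$ meets $S_\sigma$ once, transversally, and meets no other belt sphere.

\emph{Step 4: Surgery on the loops.} We use the Montesinos trick \cite{Mo}. There are coordinates $|y|<1$ on a thin neighborhood of the arc in which $f$, near $\lambda_\sigma$, is the projection of
\[
\{(z,y)\in\C\times\R^n:\ z^2=y_1^2-y_3^2-\dots-y_n^2-c+iy_2\},
\]
with $c>0$ small. Here $\lambda_\sigma$ lies over the segment $|y_1|\le\sqrt c$ of the first axis. Replace $c$ by $c(1-2\chi(y))$, where $\chi$ is a cut-off function equal to $1$ for $|y|\le1/2$. Eliminating $y_2$ shows that this is a Morse surgery along $\lambda_\sigma$. The projection is again a double cover branched along a smooth submanifold. The smooth structure of such a cover is unique up to isotopy, so we may take its branch points to be round.

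By handle cancellation \cite[Theorem 5.4]{Mi}, the resulting manifold is diffeomorphic to $M$. The diffeomorphism is the identity outside disjoint balls in $M$, namely neighborhoods of the sets $\sigma'\cup\lambda_\sigma\cup\Delta_\sigma^+$. This defines $f'$.

All changes to $f$ were homotopies or were supported in balls. Since $\pi_n$ of a torus vanishes, (a) follows. Near each point, either $f'$ satisfies \eqref{eq:fat} with a controlled constant, or it is a local diffeomorphism, or it has a round branch point. The first case holds near $\partial M$. In the other two cases $f'$ is locally $3$-BLD for a suitable smooth metric. The condition $L^{-2}G(v,v)\le|Df'v|^2\le L^2G(v,v)$ is convex in $G$, so a partition of unity gives (b). In particular, $f'$ is BLD.
\end{proof}

\begin{corollary}\label{cor:uniform}
Suppose that $F\colon\R^n\to N$ is Lipschitz and that $\int_QJ_F\ge c|Q|$ for some $c>0$ and all large cubes $Q$. Then $N$ is BLD-elliptic.
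\end{corollary}

\begin{proof}
Divide $\R^n$ into cubes of large integer side $l$. Change $F$ in a unit ball of each cube so that it contains a translate of one fixed reservoir. This is possible by Lemma \ref{lem:reservoir}, since $N$ is simply connected. Then jiggle $F$. The family $\mathcal F$ does not depend on $l$. On each cube the integral of the Jacobian is at least $cl^n-Cl^{n-1}$, whereas $a\le Cl^{n-1}$. So Theorem \ref{thm:cancel} applies in each cube if $l$ is large. Only finitely many different maps of cubes occur, and hence the resulting map is BLD.
\end{proof}

\section{Connections and length scales}\label{sec:conn}

In this section we replace maps into $N$ by Chen's formal power series connections \cite{Ch}. All forms are flat in Whitney's sense, that is, bounded with bounded exterior derivative. Such forms can be restricted to faces and pulled back by Lipschitz maps; see \cite[Section 2]{BM}.

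Let $\g$ be the free graded Lie algebra on the reduced real homology of $N$, with $H_k$ placed in degree $k-1$. Let $\g^k$ be the subalgebra generated by $H_2,\dots,H_k$, so that $\g^1=0$ and $\g^n=\g$. The minimal Lie model of $N$ is $(\g,\partial_2+\partial_3+\cdots)$, where $\partial_j$ raises bracket length by $j-1$ and $\partial_2$ is dual to the cup product \cite[Sections 22--24]{FHT}.

We consider $\g$-valued forms, giving degree $p-q$ to a $p$-form with values of degree $q$. For $\eps\ge0$, let $D_\eps=d+\sum_j\eps^{j-2}\partial_j$. An \emph{$\eps$-connection} is an element $\tau$ of degree one with
\[
D_\eps\tau+\tfrac12[\tau,\tau]=0.
\]
All its components are forms of degree at least two. Elements $\xi$ of degree zero act by the \emph{gauge transformations}
\[
e^\xi\tau=\tau+\sum_{i\ge0}\frac{(\operatorname{ad}\xi)^i}{(i+1)!}\big([\xi,\tau]-D_\eps\xi\big).
\]
The sum is finite. Write $\tau_m$ for the part of bracket length $m$, and set
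\[
|\tau|_t=\max_mt^{1-m}\|\tau_m\|_\infty,\qquad
\|\xi\|_t=\max_mt^{-m}\big(\|\xi_m\|_\infty+t\|d\xi_m\|_\infty\big).
\]
To \emph{take $t$ as the unit} is to replace the coefficients of $\tau_m$ by those of $t^{1-m}\tau_m(tx)$. This turns $|\cdot|_t$ into $|\cdot|_1$, and $\eps$-connections into $(\eps/t)$-connections.

The part $\tau_1$ is a linear map from reduced cohomology to closed forms, and $(e^\xi\tau)_1=\tau_1-d\xi_1$. On $\R^n$ we write $J(\tau)\,dx$ for its value on the orientation class. A $0$-connection with $\tau=\tau_1$ is called \emph{strict}. It is the same thing as an algebra homomorphism from cohomology to closed forms.

We fix an embedding $\phi\colon H^*(N;\R)\to\bigwedge^*\R^n$ and view it as a constant strict connection. After a linear change of variables, $J(\phi)=1$. A connection $g^*\phi$, where $g$ is a Lipschitz map into $\R^n$ or a flat torus, is called \emph{Euclidean}. Note that $J(g^*\phi)=J_g$.

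\begin{lemma}\label{lem:gauge}
Let $\eps,\eps'\in[0,1]$.
\begin{enumerate}
\item[(a)] The two ends of an $\eps$-connection $\tau$ on $P\times[0,1]$ are related by a gauge transformation $e^\xi$. Over each open subset of $P$, the norm $\|\xi\|_1$ is bounded in terms of $|\tau|_1$, and $\xi=0$ if $\tau$ is pulled back from $P$ there.
\item[(b)] On a cube, every $\eps$-connection is $\tau=e^a0$ with $\|a\|_1\le C$. There is an $\eps'$-connection $\tau'$ with $\tau'_1=\tau_1$ and $|\tau-\tau'|_1\le C|\eps-\eps'|$.
\item[(c)] Any two $\eps$-connections on a cube satisfy $\tau'=e^\xi\tau$ with $\|\xi\|_1\le C|\tau-\tau'|_1$, and with $\xi_1=0$ if $\tau_1=\tau_1'$.
\end{enumerate}
The constants depend only on upper bounds for the side of the cube and the norms of the connections.
\end{lemma}

\begin{proof}
Let $\tau^0$ be the pull-back of the bottom end. We solve $e^\Xi\tau^0=\tau$ by induction on the length. If the equation holds in lengths below $m$, then the part $\omega$ of length $m$ of $\tau-e^\Xi\tau^0$ is closed and vanishes on the bottom. Integration along the intervals gives $\Xi_m$ with $d\Xi_m=-\omega$. Restricting $\Xi$ to the top proves (a).

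Apply (a) to the pull-back by a linear contraction of the cube. This gives $a$ as a bounded polynomial function of $(\tau,\eps)$, with $a_1$ depending only on $\tau_1$. In (b), let $\tau'$ be $e^a0$ computed with $D_{\eps'}$. In (c), let $e^\xi=e^{a'}e^{-a}$.
\end{proof}

Let $X_k$ be a formal simply connected finite complex of dimension at most $k$ whose rational cohomology is $H^*(N;\Q)/H^{>k}$. Its Lie model is $(\g^k,\partial_2)$. Connections correspond to homomorphisms from the cochain algebra of the Lie model into forms, and this cochain algebra is a Sullivan model. Hence there are a $1$-connection $\theta_N$ on $N$ and $\g^k$-valued $0$-connections $\theta_k$ on $X_k$ which induce the identity in cohomology.

We need three published results. The first is Manin's shadowing principle \cite[Theorem 4.1]{Ma}; for flat forms see \cite[Section 6]{BM} and \cite[Section 4]{BGM}. It is stated there for the minimal Sullivan model, and a fixed homotopy equivalence of models puts it in the following form.

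\begin{theorem}[Manin]\label{thm:shadow}
Let $(X,\theta)$ be $(N,\theta_N)$ or $(X_k,\theta_k)$. Let $P$ be a cube of side at least one, or its boundary. Let $\tau$ be a connection on $P$ of the same type as $\theta$, gauge equivalent to zero, with $|\tau|_1\le\Lambda$. Then $e^\xi\tau=f^*\theta$, where $f\colon P\to X$ is null-homotopic and $C$-Lipschitz, and $\|\xi\|_1\le C$. The constant $C=C(\Lambda)$ does not depend on the side of $P$.
\end{theorem}

Restricting $\phi$ to the coordinate $k$-planes embeds $H^*(X_k;\R)$ into a direct sum of exterior algebras. By \cite[Theorem C]{BGM}, a formal space with such an embedding is \emph{scalable}. By \cite[Theorem A]{BM}, this has two consequences: $\theta_k$ can be taken strict, and null-homotopic $l$-Lipschitz maps from a fixed sphere to $X_k$ have $C(l+1)$-Lipschitz null-homotopies.

\begin{lemma}\label{lem:refine}
Let $P_0\subset P$ be complexes of unit cubes of dimension at most $n$. Let $0<\ell\le1$ and $\eps\le\ell^n$. Suppose that a $\g^k$-valued $\eps$-connection satisfies $|\tau|_1\le\Lambda$ on $P$ and $|\tau|_\ell\le\Lambda$ on $P_0$. Then there is a $\g^k$-valued $\xi$, vanishing on $P_0$, with
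\[
\|\xi\|_1\le C(\Lambda)\quad\text{and}\quad|e^\xi\tau|_\ell\le C(\Lambda).
\]
The integral of $J$ over each $n$-cube is unchanged.
\end{lemma}

\begin{proof}
Suppose first that $\eps=0$, $P=[0,1]^j$, and $P_0=\partial P$. Take $\ell$ as the unit and write $\tau=e^{-\zeta}f^*\theta_k$ on $\partial P$ by Theorem \ref{thm:shadow}. By scalability, $f$ extends to a $C$-Lipschitz map of $P$ which is constant on the middle third. Extend $\zeta$ by a cut-off. In the original unit we obtain a connection $\tau'$ with $|\tau'|_\ell\le C$ which equals $\tau$ on $\partial P$ and vanishes on the middle third.

Write $\tau=e^a0$, $\tau'=e^{a'}0$, and $e^z=e^{-a'}e^a$ on $\partial P$. Then $e^z0=0$, which means that $D_0z=0$. The cocycle $z$ is exact if and only if the bounded class
\[
c(\tau,\tau')=\Big[\int_{\partial P}z\Big]\in H_{j-1}(\g^k,\partial_2)
\]
vanishes. Brackets of such cocycles are exact. Hence inserting a compactly supported connection $\sigma$ into the middle third changes this class by $c(0,\sigma)$.

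We claim that each class in a bounded set equals $c(0,\sigma)$ for a bounded strict $\sigma$. The assignment $f\mapsto c(0,f^*\theta_k)$ induces, up to sign, the standard isomorphism $\pi_j(X_k)\otimes\R\to H_{j-1}(\g^k)$; see \cite{Be}. So the classes of strict connections span. They can be added by juxtaposition and negated by reflection. Replacing the coefficients $\sigma(x)$ by $\sigma(x/\mu)$, $0<\mu\le1$, multiplies the part of length $m$ of the class by $\mu^{j+m-1}$. The tangent vectors of these polynomial curves span, so a finite sum of the curves covers an open set. The claim follows by taking differences and bounded multiples.

The norm of a strict connection does not depend on the scale. We may therefore assume that $z=D_0y$, with $y$ bounded by the open mapping theorem. Extend $y$ to $P$. Then $e^{a'}e^{D_0y}e^{-a}$ is bounded, is trivial on $\partial P$, and takes $\tau$ to $\tau'$.

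If $0<\eps\le\ell^n$, apply this to the $0$-connection of Lemma \ref{lem:gauge}(b), and use the same $\xi$ for $\tau$. The error in $|\cdot|_\ell$ is at most $C\eps\ell^{-n}\le C$.

For general $P$, treat the faces outside $P_0$ in order of increasing dimension. Extend each gauge transformation to the higher faces by coning and a cut-off. On a $j$-face the connection has values in $\g^{\min(j,k)}$, and we work in this subalgebra. Then $J$ changes only when $j=n$, and it changes by the derivative of a form vanishing on the boundary of the cube.
\end{proof}

\section{Walls and Euclidean connections}\label{sec:walls}

In this section we construct walls along which derivatives can be prescribed, and we make connections Euclidean away from walls. A \emph{wall of mesh $d$} is a closed null set $Z\subset\R^n$ whose complementary components, called \emph{chambers}, have diameter at most $d$. The first lemma is proved by an iteration in the manner of Nash and Gromov.

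\begin{lemma}\label{lem:wall}
For $0<\delta<1$ there are a smooth map $w\colon\R^n\to\R^n$ and a wall $Z$ of mesh one, both $\Z^n$-periodic, such that
\[
|w|\le1,\qquad|D^2w|\le e^{C(n)/\delta},\qquad\dist(Dw,\{uI:0\le u\le1\})\le\delta,
\]
and $|Dw-I|\le\delta$ on $Z$.
\end{lemma}

\begin{proof}
By holonomic approximation \cite[Theorem 3.1.1]{EM}, a section of a jet bundle can be approximated by the jet of a map near a slightly perturbed copy of any polyhedron of positive codimension. Apply this to the section $(0,I)$ and the $(n-1)$-skeleton of a fine grid on the torus. We obtain a periodic map $v$ and a periodic wall $Z_0$ of mesh one with $|Dv-I|\le1/10$ on $Z_0$.

Fix an integer $m$ and let $w_0=0$ and $\nu_0=1$. Suppose that $|D^2w_j|\le\nu_j$ and that $|Dw_j-\frac jmI|\le\frac1m$ on a wall $Z_j$ of mesh one. Let $\varrho=(10nm\nu_j)^{-1}$. Mollify $\frac{j+1}mI-Dw_j$ at scale $\varrho$, and multiply by a cut-off function which equals $1$ on $U_\varrho(Z_j)$ and vanishes outside $U_{2\varrho}(Z_j)$. The result $E$ satisfies $|E|\le3/m$ and $|D^iE|\le C\varrho^{-i}/m$ for $i=1,2$. Put
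\[
w_{j+1}(x)=w_j(x)+E(x)v(\nu x)/\nu,
\]
where $\nu$ is an integer close to a large fixed multiple of $1/\varrho$.

Then $|Dw_{j+1}-\frac{j+1}mI|\le\frac1m$ on $U_\varrho(Z_j)\cap\nu^{-1}Z_0$. Also $|Dw_{j+1}-\frac jmI|\le C/m$ on the support of $E$, and $|D^2w_{j+1}|\le C\nu_j=:\nu_{j+1}$. Let $Z_{j+1}$ be the union of the boundaries of those chambers of $\nu^{-1}Z_0$ whose closures meet $Z_j$. A chamber of $Z_{j+1}$ is one of these chambers or is disjoint from $Z_j$, so $Z_{j+1}$ has mesh one. Take $w=w_m$ and $Z=Z_m$, with $m$ about $C/\delta$.
\end{proof}

The use of constant forms on cells in the next proof follows \cite[Section 5]{BGM}.

\begin{lemma}\label{lem:euclid}
For each $\Lambda$ there are $C,c>0$ with the following property. Let $Z_1,\dots,Z_n$ be walls and $\eta_1,\dots,\eta_n\in(0,1]$. Suppose that $Z_{k-1}$ has mesh $c\eta_k$ and $\eta_{k-1}\le c\eta_k$ for $k\ge2$, and let $\ell\le c\eta_1$. Let $\Omega$ be a chamber of $Z_n$, and let $\tau$ be a $0$-connection with $|\tau|_\ell\le\Lambda$ on a cube containing $\Omega$.

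Then there is $\xi$, supported in $\Omega$, with $\|\xi\|_1\le C$ and $|e^\xi\tau|_\ell\le C$, such that $e^\xi\tau=g^*\phi$ on each chamber of $Z_1$ meeting $\Omega\setminus\bigcup_kU_{\eta_k}(Z_k)$. Here $g$ is a $C$-Lipschitz map from that chamber to $\R^n$.
\end{lemma}

\begin{proof}
We first normalize $\theta_k$, for $k\ge2$. The only component of a connection on $X_k$ which lies outside $\g^{k-1}$ is an $H_k$-valued $k$-form. Call it the top component. Since $\phi$ is injective, each element of $H_k$ is a sum of integrals of $\phi$ over $k$-dimensional parallelepipeds. So we can choose disjoint polyhedral discs $D_i$ inside the $k$-simplices, and Lipschitz maps $g_i\colon D_i\to\R^n$ of rank less than $k$ near $\partial D_i$, with the following property. The top components of the $g_i^*\phi$, extended by zero, give a form $\omega$ cohomologous to the top component of $\theta_k$.

By Lemma \ref{lem:gauge}(c) and a cut-off, we may arrange that $\theta_k=g_i^*\phi$ on $D_i$. Its top component then differs from $\omega$ by the derivative of a form which vanishes on slightly smaller discs $D_i'$. A further gauge transformation removes this difference. The connection is now Euclidean on $\bigcup D_i'$, and it is $\g^{k-1}$-valued outside a compact subset of the interior of $\bigcup D_i'$.

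Apply Lemma \ref{lem:refine} in $\g^{k-1}$ to a cubical subdivision of the complement of these discs, relative to their boundaries. For every $\ell'\le1$ we obtain a connection $\theta'$, related to $\theta_k$ by a bounded gauge transformation, with $|\theta'|_{\ell'}\le C$. On each ball of a fixed small radius it is Euclidean or $\g^{k-1}$-valued.

Now let $\tau$ be $\g^k$-valued, with $|\tau|_\ell$ bounded, on a cube containing a chamber $\Omega'$ of $Z_k$. Take $\eta_k/10$ as the unit, and let $\ell'=10\ell/\eta_k$. Theorem \ref{thm:shadow} gives a bounded gauge transformation from $\tau$ to $f^*\theta'$, where $f$ is $C$-Lipschitz. Cut it off between the distances $2$ and $3$ from the complement of $\Omega'$. Apply Lemma \ref{lem:refine} to the unit cubes meeting this transition zone, relative to the others. In the original unit, we have changed $\tau$ inside $\Omega'$ and kept $|\tau|_\ell$ bounded. The result is Euclidean or $\g^{k-1}$-valued on each cube of radius $c\eta_k$ centered in $\Omega'\setminus U_{\eta_k}(Z_k)$.

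We use this for $k=n,\dots,2$. Before stage $k$, each chamber of $Z_k$ meeting $\Omega\setminus\bigcup_{j>k}U_{\eta_j}(Z_j)$ either carries a Euclidean connection, or lies in a cube on which the connection is $\g^k$-valued. We modify the connection in the chambers of the second kind. Since $Z_{k-1}$ has mesh $c\eta_k$, the same statement then holds for $k-1$. As $\g^1=0$ and the zero connection is Euclidean, the statement for $k=1$ is the claim.
\end{proof}

\section{Descent through the scales}\label{sec:descent}

In this section we pass from one scale to the next without loss in the constants. A constant is \emph{absolute} if it depends only on $N$, $\phi$, and the models fixed above. Let $\gamma=1/(10n)$. The constants $L$, $\Lambda$, and $K$ in the following definition are determined in the proof of Lemma \ref{lem:step}.

A \emph{state at scale $t$} consists of a $1$-connection $\tau$ on $\R^n$ and finitely many \emph{pieces} $(B,r,G)$. Here $B$ is a closed set, $r\ge t$, and $G$ is a Riemannian metric on $B^+=U_{r+3t}(B)$. We require that the sets $B^+$ are disjoint and that the following conditions hold.
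\begin{enumerate}
\item[(S1)] Outside the sets $B$, we have $|\tau|_t\le\Lambda$ and $J(\tau)\ge1/\Lambda$.
\item[(S2)] On $B^+$, we have $|\tau-\tau_1|_r\le r^{-1/2}$, and locally $\tau_1=g^*\phi$ for a map $g$ which is $L$-BLD with respect to $G$.
\item[(S3)] The metric $G$ is locally $K/r$-Lipschitz. Its eigenvalues lie in $[1/K(r),K(r)]$, where $K(r)=K(1+(\log r)^{-1/4})$. On the \emph{collar} $B^+\setminus B$ they lie in $[1/2,2]$.
\end{enumerate}
A piece is \emph{young} if $r\le t^{1+\gamma}$.

\begin{lemma}\label{lem:step}
There are $L$, $\Lambda$, $K$, and $s\ge3$ with the following property. For large $t$, a state at scale $t$ with only young pieces gives rise to a state at scale $t/s$. The latter has the same pieces and one new piece, with $r=t/s$.
\end{lemma}

\begin{proof}
We choose first $L=L(n)$ and the absolute constants, then $\Lambda$, then small numbers $\beta$ and $\ell$ in this order, then $K$, and finally the lower bound for $t$. Constants $C_\Lambda$ may depend on $\Lambda$, but not on later choices. We take $1/\ell$ to be an integer.

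Take $t$ as the unit, so that $\eps=1/t$. We call $\tau$ \emph{almost Euclidean} where $\tau_1=g^*\phi$ and $|\tau-\tau_1|_1=O(1/t)$. The implied constant may depend on everything except $t$ and the state.

Let $R$ be the union of the unit grid cubes which miss all sets $U_{r+1}(B)$. We change $\tau$ only in $R$. The cubes of $R$ touching $\partial R$ lie in collars, and so do the points outside $R\cup\bigcup B$. The pieces are young and $n\gamma<1/2$. Therefore, for each fixed $\ell'>0$ and large $t$, conditions (S2) and (S3) give absolute bounds for $|\tau|_{\ell'}$ and $1/J(\tau)$ in the collars.

\emph{Step 1: Reduction to a thin set.} Apply Lemma \ref{lem:refine} on $R$, relative to the cubes touching $\partial R$. Then $|\tau|_\ell\le C_\Lambda$ on $R$, and still $\int_QJ\ge1/\Lambda$ for each unit cube $Q\subset R$.

Let $C_1\ge1$ be the constant which Lemma \ref{lem:euclid} provides for the bound $C_\Lambda+1$, and let $\lambda=2^{-n}/C_1$. Take $w$ and $Z$ from Lemma \ref{lem:wall} with $\delta=\lambda/10$, and define
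\[
h_k(x)=x-(1-\lambda)d_kw(x/d_k),\qquad Z_k=h_n\circ\dots\circ h_k(d_kZ),
\]
where $1/d_k$ is an integer. The map $h=h_n\circ\dots\circ h_1$ is a $C_\Lambda$-bilipschitz diffeomorphism. We have $|Dh_k|\le2$ everywhere and $|Dh_k|\le2\lambda$ near $d_kZ$. Choose $d_n,\eta_n,\dots,d_1,\eta_1$ successively so small that
\begin{itemize}
\item the hypotheses of Lemma \ref{lem:euclid} on the walls hold;
\item $Z_n$ has mesh $\beta$, and $|h-\id|\le\beta$;
\item the set $h^{-1}(\bigcup_kU_{2\eta_k}(Z_k))$ has density at most $\beta$, and on it $|Dh|\le2^n\lambda=1/C_1$.
\end{itemize}

For each chamber of $Z_n$ contained in $R$, approximate $\tau$ by a $0$-connection on a surrounding cube, using Lemma \ref{lem:gauge}(b). Apply to $\tau$ the gauge transformation which Lemma \ref{lem:euclid} gives for this approximation. Within distance $1/2$ of $\partial R$ the input has absolute bounds, and hence so does the output. Then pull back by $\id+\chi(h-\id)$, where $\chi=\min(1,\dist(\cdot,\R^n\setminus R)/\beta)$.

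Divide $R$ into \emph{small cubes} of side $\ell$. Call a small cube \emph{bad} if it meets
\[
S=h^{-1}\Big(\bigcup_kU_{\eta_k}(Z_k)\Big)\cup U_{3\beta}(\partial R),
\]
and \emph{good} otherwise. We have achieved the following.
\begin{enumerate}
\item[(i)] On each component of the union of the good cubes, $\tau$ is almost Euclidean, with a single map $g$ into $\R^n$.
\item[(ii)] The quantities $|\tau|_\ell$ and $|Dg|$ are at most $C_\Lambda$. They are at most an absolute constant $C_0$ on a neighborhood of $S$ whose width does not depend on $\ell$.
\item[(iii)] In each unit cube $Q\subset R$, the bad cubes have total volume at most $C\beta$, and $\int_QJ\ge1/\Lambda-C_\Lambda\beta$.
\end{enumerate}
For (iii), note that the gauge transformations preserve the integral of $J$ over each chamber of $Z_n$, and that the pull-back moves points by at most $\beta$.

\emph{Step 2: A map into a torus.} From now on we take the side of the small cubes as the unit, and call the cubes $Q$ \emph{large}. Let $\Gamma$ be the union of the good cubes and of all vertices and edges of small cubes which are disjoint from $\partial R$. Then $\Gamma\cap Q$ is connected for each large cube $Q$.

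Let $Y=\R^n/p\Z^n$, where the absolute constant $p\ge C_0$ is fixed below. Regard $g$ as a map into $Y$. Extend it to $\Gamma$ by zero on the remaining vertices and by shortest geodesics on the remaining edges. In the interior of each large cube, choose a small cube $q_0$ which meets no good cube. Redefine $g$ on $n$ edges of $q_0$ outside a spanning tree so that they run around the $n$ coordinate circles of $Y$. Since connections vanish on edges, $\tau$ is almost Euclidean on all of $\Gamma$.

Let $\kappa$ be the map which, in each coordinate, collapses the intervals $[j-\frac14,j+\frac14]$ to $j\in\Z$ and is linear between them. Interpolate it to the identity within distance $1/2$ of $\partial R$, and replace $\tau$ and $g$ by $\kappa^*\tau$ and $g\circ\kappa$. The integral of $J$ over each small cube is unchanged, and $\tau$ is now almost Euclidean on $U_{1/4}(\Gamma)$. Put $W=U_{1/8}(\Gamma)$.

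Next we change $g$ by Lipschitz homotopies supported in the interior of $U_{1/4}(\Gamma)$. By Lemma \ref{lem:gauge}(a), such a homotopy changes $g^*\phi$ by a gauge transformation with local bounds. We always apply the same transformation to $\tau$, which thus stays almost Euclidean.

\emph{Step 3: Moving volume into the bad cubes.} Each bad cube $q$ has a vertex in $\Gamma$. In coordinates $q=[0,1]^n$ based at that vertex, $g$ is constant on $(0,\frac14)^n$. Fix a Lipschitz map $v$, compactly supported in $(0,\frac14)^n$, as follows. It sends a ball in $(0,\frac18)^n$ negatively, and a ball in $(\frac18,\frac14)^n$ positively, onto the same ball of $\R^n$. It sends everything else into the boundary of that ball. Add $pv$ to $g$. For a large absolute $p$ we obtain
\begin{equation}\label{eq:supply}
\int_{q\setminus W}J(\tau)\ge2\quad\text{for every bad cube }q.
\end{equation}

Use Lemma \ref{lem:reservoir} to create a reservoir in $W$, in a thin neighborhood of the edges of each $q_0$ which misses the supports of the maps $v$. We use one model throughout, scaled by $p$. Near the bad cubes, $|Dg|\le\rho_0:=C(n)p$. By (ii), if $\ell$ is small, then everywhere
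\[
|Dg|\le\rho:=\min\big(C_\Lambda,\rho_0\exp\dist(\cdot,\text{bad cubes})\big),
\]
where we take $C_\Lambda\ge\rho_0$.

Jiggle $g$ on $U_{3/16}(\Gamma)$ with a dyadic mesh $\mu$, and interpolate back in a layer of width $\mu$. The constant $L_0$ in \eqref{eq:fat} depends only on $n$. Let $\Delta$ be a negative simplex outside $W$ which touches $W$, with the origin at its barycenter. Precompose the affine map $g|\Delta$ with the radial map which fixes $\partial\Delta$, takes $\Delta\setminus\frac12\Delta$ onto $2\Delta\setminus\Delta$, and dilates $\frac12\Delta$ by four.

After this, $g$ is $C(n)$-BLD with respect to $\rho_0^2dx^2$ on $W'\setminus W$, where $W'=U_{c(n)\mu}(W)$. These changes, and the replacement of $W$ by $W'$, affect the integral in \eqref{eq:supply} by at most $C\rho_0^n\mu$. We fix an absolute $\mu$ for which $\int_{q\setminus W'}J\ge1$.

The set $q\setminus W'$ is a connected union of overlapping boxes, and it has finitely many possible shapes. Hence there is an $(n-1)$-form $\omega$ with an absolute bound, vanishing outside this set, for which $J\,dx-d\omega$ is constant on the set. Apply the gauge transformation given by $\omega\otimes[N]$. Now $J\ge1$ on $R\setminus W'$, and $|\tau|_1$ has an absolute bound on $R\setminus W$.

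\emph{Step 4: Cancellation.} Let $M$ be the interior of $W\cap Q$, for a large cube $Q$. It is connected and contains a reservoir. Subdivide the triangulation so that the simplices embed into $Y$. The family $\mathcal F$ of their maps depends on $\Lambda$, but not on $\beta$ or $\ell$. By (iii),
\[
\int_MJ_g\ge(1/\Lambda-C_\Lambda\beta)\ell^{-n}-C_\Lambda\ell^{1-n},
\qquad a\le C_\Lambda(\beta\ell^{-n}+\ell^{1-n}).
\]
So Theorem \ref{thm:cancel} applies when $\beta$ and $\ell$ are small. After a homotopy supported in $W$, the map $g$ is $L$-BLD on $W'$ with respect to a metric $G$ which equals $\rho_0^2dx^2$ on $W'\setminus W$. This defines $L=L(n)$.

Only finitely many triples $(M,g,\rho)$ occur up to translation. Hence the homotopies, which we take to be linear, and the metrics $G$ have bounds independent of $t$ and of the state.

\emph{Step 5: The new collar.} Let $\chi$ be a smooth cut-off function which is supported in the layer $W'\setminus W$ and equals $1$ on its middle third. Apply Lemma \ref{lem:wall} with $\delta=1/(10\rho_0)$, and pull back $\tau$, $g$, and $G$ by
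\[
x\mapsto x-(1-\rho_0^{-1})\chi(x)\,d\,w(x/d).
\]
For a small absolute $d$, this is a diffeomorphism with an absolute bilipschitz constant. The new metric has eigenvalues in $[2/3,3/2]$ on the part of $dZ$ lying in the middle third.

Let $B$ be the closure of the union of those chambers of $dZ$ which meet $W$ or the inner half of the layer. Then $\partial B$ lies in that part of $dZ$. So there is an absolute $b>0$ such that $U_{4b}(B)\subset W'$ and the eigenvalues of $G$ lie in $[1/2,2]$ on $U_{4b}(B)\setminus B$.

Put $s=1/(b\ell)$ and return to the original unit. Outside $B$ and the old pieces, $|\tau|_{t/s}$ and $1/J(\tau)$ have absolute bounds. We take $\Lambda$ larger than these bounds, than $|\phi|_1+1$, and than the absolute bounds in the proof of Lemma \ref{lem:renew}. Then (S1) holds. The new piece $(B,t/s,G)$ satisfies (S2) for large $t$, because $\tau$ is almost Euclidean on $W'$. It satisfies (S3) for a large $K$, by the finiteness in Step 4. Finally, its set $B^+$ lies in $R$, whereas the sets $B^+$ of the old pieces, taken at the new scale, miss $R$.
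\end{proof}

The error in (S2) becomes significant at scales much smaller than $r$. The next lemma moves it into walls before this happens.

\begin{lemma}\label{lem:renew}
For large $t$, a piece $(B,r,G)$ of a state at scale $t$ with $t^{1+\gamma}<r\le(st)^{1+\gamma}$ can be replaced by a young piece, after a change of $\tau$ in $B^+$.
\end{lemma}

\begin{proof}
Here the constants $C$ may depend on $K$ and $s$. Let
\[
\delta=(\log t)^{-1/2},\qquad d=t^{1+\gamma/2},\qquad r'=t^{1+\gamma/4},
\]
and take $w$ and $Z$ from Lemma \ref{lem:wall}. Let $\chi$ be a cut-off function equal to $1$ on $U_{r/2}(B)$ and to $0$ outside $U_{3r/4}(B)$. Let $E$ be the mollification of $\chi(G^{-1/2}-I)$ at scale $\delta r$, and put
\[
h(x)=x+d\,E(x)w(x/d).
\]
At each point of $B^+$, the matrix $Dh$ is within $C\delta$ of $(1-u)I+uG^{-1/2}$ for some $u\in[0,1]$. On $dZ\cap U_{r/2}(B)$ we may take $u=1$. Thus $h$ is a diffeomorphism supported in $U_r(B)$, and $G'=h^*G$ satisfies
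\begin{equation}\label{eq:metric}
G'=\big((1-u)G^{1/2}+uI\big)^2+O(\delta).
\end{equation}
Since $K(r')-K(r)\ge c(\log t)^{-1/4}$, which is much larger than $\delta$, the eigenvalues of $G'$ lie in $[1/K(r'),K(r')]$. The Lipschitz constant of $G'$ is at most $Ce^{C/\delta}/d\le\delta/r'$. Replace $\tau$ by $h^*\tau$.

Let $\Omega$ be a chamber of $dZ$ meeting $U_{r/4}(B)$. It lies in a cube of radius $d$ inside $U_{r/2}(B)$, on which $\tau_1$ is a $0$-connection. Apply Lemma \ref{lem:gauge} with $d$ as the unit. Part (b) gives a $1$-connection $\tau'$ on this cube with $\tau'_1=\tau_1$ and $|\tau'-\tau_1|_d\le C/d$. By (S2) and part (c), we have $\tau'=e^\xi\tau$ with
\[
\xi_1=0,\qquad\|\xi\|_d\le Cr^{-1/2}(r/d)^n.
\]
Cut off $\xi$ between the distances $r'$ and $2r'$ from the complement of $\Omega$, and apply it to $\tau$. Do this in all such chambers. The part $\tau_1$ is unchanged, and throughout $B^+$,
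\[
|\tau-\tau_1|_t\le Cr^{-1/2}(r/t)^n\le1.
\]

Let $B'$ consist of the points of these chambers at distance at least $10r'$ from $dZ$. On $U_{r'+3t}(B')$ the connection equals $\tau'$, so
\[
|\tau-\tau_1|_{r'}\le Cd^{-1}(d/r')^n\le(r')^{-1/2}.
\]
A point of $B^+\setminus B'$ lies outside $U_{r/4}(B)$ or within $10r'$ of $dZ\cap U_{r/2}(B)$. In the first case the eigenvalues of $G'$ lie in $[1/3,3]$, by \eqref{eq:metric} and (S3). In the second case, which includes the new collar, $G'=I+O(\delta)$. Hence $|\tau|_t$ and $1/J(\tau)$ have absolute bounds on $B^+\setminus B'$, and $(B',r',G')$ is the required young piece.
\end{proof}

\section{Closed BLD-elliptic manifolds}

In this section we complete the proof of Theorem \ref{thm:main}.

\begin{proof}[Proof that {\rm(4)} implies {\rm(3)}]
Fix $t_*$ so large that Lemmas \ref{lem:step} and \ref{lem:renew} hold for $t\ge t_*$. Let $t_0=s^jt_*$, and let $A$ be a large constant. By Lemma \ref{lem:gauge}(b), with $t_0$ as the unit, there is a $1$-connection $\tau$ on $[-At_0,At_0]^n$ with $\tau_1=\phi$ and $|\tau-\phi|_{t_0}\le C(A)/t_0$. For large $j$ it satisfies (S1) on this cube, with no pieces.

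Apply Lemma \ref{lem:step}, then apply Lemma \ref{lem:renew} to the pieces which are no longer young, and repeat until the scale is $t_*$. Both constructions are local. The first uses data within distance $Ct$, and the second within distance $Cr$, where $r\le t_0$ is comparable to $t^{1+\gamma}$. We can therefore carry them out on a cube which shrinks by these amounts at each step. The total loss is at most $Ct_0$, with $C$ independent of $A$. So, for $A$ large, the cube $[-t_0,t_0]^n$ remains.

At the end all pieces have $t_*\le r\le t_*^{1+\gamma}$. Conditions (S1)--(S3) then give
\[
|\tau|_1\le C\quad\text{and}\quad J(\tau)\ge1/C\quad\text{on }[-t_0,t_0]^n,
\]
with $C$ independent of $j$. By Theorem \ref{thm:shadow}, there is a $C$-Lipschitz map $F_j$ from this cube to $N$ with $F_j^*\theta_N=e^\xi\tau$ and $\|\xi\|_1\le C$. The value of $(\theta_N)_1$ on the orientation class differs from the normalized volume form by an exact form. Stokes' theorem thus gives
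\[
\int_QJ_{F_j}\ge c|Q|-C|Q|^{1-1/n}
\]
for every subcube $Q$, with $c>0$ independent of $j$.

A subsequence of $(F_j)$ converges locally uniformly to a Lipschitz map $F\colon\R^n\to N$. By weak continuity of Jacobians, $F$ satisfies the same inequality on every cube. Hence $N$ is BLD-elliptic by Corollary \ref{cor:uniform}.
\end{proof}

\end{document}
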